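\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\renewcommand\lg{{\mathfrak g}}
\newcommand\lh{{\mathfrak h}}
\newcommand\levi{{\mathfrak l}}
\newcommand\lu{{\mathfrak u}}
\newcommand\lnil{{\mathfrak n}}
\newcommand\ZZ{{\mathbb Z}}\newcommand\QQ{{\mathbb Q}}
\newcommand\RR{{\mathbb R}}\newcommand\CC{{\mathbb C}}
\newcommand\cK{{\mathcal K}}\newcommand\cS{{\mathcal S}}
\newcommand\cX{{\mathring{X}}}
\newcommand\inv{^{-1}}
\newcommand\ul{\underline}
\newcommand\bleq{\preccurlyeq}\newcommand\bgeq{\succcurlyeq}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ho}{H}
\renewcommand{\theenumi}{\roman{enumi}}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}
\theoremstyle{remark}
\newtheorem*{NB}{Remark}

\title[The tensor cone of a Kac-Moody Lie algebra]{The exact tensor cone of a symmetrizable Kac-Moody Lie algebra}
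\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\lg$ be a symmetrizable Kac-Moody Lie algebra. Its tensor cone is the set of tuples $(\lambda_1,\dots,\lambda_s,\mu)$ of dominant weights such that $L(N\mu)$ embeds in $L(N\lambda_1)\otimes\cdots\otimes L(N\lambda_s)$ for some $N\geq 1$. This cone need not be closed. We determine it exactly, boundary included, with no assumption on the type of $\lg$ or on the weights. It is defined by the Brown-Kumar inequalities together with one elementary condition. For two factors, this condition says that $\mu-\lambda_1$ and $\mu-\lambda_2$ lie in the convex hulls of the Weyl group orbits of $\lambda_2$ and $\lambda_1$ respectively. It cannot be omitted in general. This extends Ressayre's theorem on untwisted affine Lie algebras, and gives the correct form of the Brown-Kumar conjecture.

We also show that membership in the cone is decided by finitely many Schubert inequalities, whose degree is bounded linearly in the height of $\lambda_1+\cdots+\lambda_s-\mu$.
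\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a symmetrizable generalized Cartan matrix indexed by a finite set $I$. Let $\lg$ be the associated Kac-Moody Lie algebra, with Cartan subalgebra $\lh$, simple roots $\alpha_i$, simple coroots $\alpha_i^\vee$, root lattice $Q$ and Weyl group $W$. We choose an integral form of $\lh$ as in \cite{Res}, and write $P_+\subset P_{+,\QQ}$ for the sets of integral and of rational dominant weights. The irreducible module of highest weight $\lambda\in P_+$ is denoted by $L(\lambda)$. For $s\geq 2$, the {\it tensor cone} $\Gamma_s(\lg)$ is the set of $(\lambda_1,\dots,\lambda_s,\mu)\in P_{+,\QQ}^{s+1}$ such that
$$
\exists N\geq 1\qquad L(N\mu)\subset L(N\lambda_1)\otimes\cdots\otimes L(N\lambda_s).
$$

When $\lg$ is finite dimensional, this cone is polyhedral, and its inequalities come from Schubert calculus \cite{BS,BK}. In general it is not closed, so that one also has to decide which points of the boundary it contains. The purpose of this paper is to describe the set $\Gamma_s(\lg)$ itself, for every $\lg$.

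\bigskip
Let $G\supset B$ be the minimal Kac-Moody group and its standard Borel subgroup. Choose $\varpi_i^\vee\in\lh_\QQ$ with $\langle\alpha_k,\varpi_i^\vee\rangle=\delta_{ik}$. Let $P_i$ be the maximal standard parabolic subgroup attached to $i\in I$, and let $W^{P_i}$ be the set of shortest representatives of $W/W_{P_i}$. The Schubert classes $\epsilon_w$, for $w\in W^{P_i}$, form a basis of $\Ho^*(G/P_i,\ZZ)$. Besides the cup product, this group carries the deformed product $\odot_0$ of \cite{BK,BrownKumar}. Finally, for $\lambda\in P_{+,\QQ}$, let $\Pi(\lambda)$ be the convex hull of $W\lambda$ in $\lh_\QQ^*$. We stress that we do not take the closure.

\begin{theo}\label{th:main}
Let $\lg$ be any symmetrizable Kac-Moody Lie algebra, let $s\geq 2$, and let $(\lambda_1,\dots,\lambda_s,\mu)\in P_{+,\QQ}^{s+1}$. Then $(\lambda_1,\dots,\lambda_s,\mu)\in\Gamma_s(\lg)$ if and only if
\begin{equation}\label{eq:weight}
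\mu-\lambda_j\in\Pi\Big(\sum_{k\neq j}\lambda_k\Big)\qquad\text{for }j=1,\dots,s,
\end{equation}
and
\begin{equation}\label{eq:ineq}
\langle\mu,v\varpi_i^\vee\rangle\leq\sum_{j=1}^s\langle\lambda_j,u_j\varpi_i^\vee\rangle
\end{equation}
whenever $i\in I$, $(u_1,\dots,u_s,v)\in(W^{P_i})^{s+1}$, and the coefficient of $\epsilon_v$ in $\epsilon_{u_1}\odot_0\cdots\odot_0\epsilon_{u_s}$ is $1$.
\end{theo}

For $s=2$ and integral weights with $\lambda_1+\lambda_2-\mu\in Q$, condition~\eqref{eq:weight} says that $\mu-\lambda_1$ is a weight of $L(\lambda_2)$ and that $\mu-\lambda_2$ is a weight of $L(\lambda_1)$.

\bigskip
Brown and Kumar \cite{BrownKumar} proved that the inequalities~\eqref{eq:ineq} are necessary. They conjectured that they are sufficient when $A$ is indecomposable, $\sum\lambda_j-\mu\in Q$ and no $\lambda_j$ is $W$-invariant. They checked this for $s=2$ in types $A_1^{(1)}$ and $A_2^{(2)}$. In finite type it is the theorem of Belkale and Kumar \cite{BK}. Ressayre \cite[Theorem~1]{Res} proved the conjecture for $s=2$ and $\lg$ untwisted affine. Kumar and Ressayre \cite{KR} then showed, for $s=2$ and any indecomposable $A$, that each inequality~\eqref{eq:ineq} defines a face of codimension one. Sufficiency in general is recorded as open in \cite{KR,GJ}.

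Theorem~\ref{th:main} tells exactly when the inequalities are enough. We say that a weight is {\it orthogonal} to $K\subset I$ if it vanishes on $\alpha_k^\vee$ for all $k\in K$.

\begin{coro}\label{cor:BK}
For $\lambda_1,\dots,\lambda_s\in P_{+,\QQ}$, the following are equivalent.
\begin{enumerate}
\item For every $\mu\in P_{+,\QQ}$ satisfying $\sum\lambda_j-\mu\in Q\otimes\QQ$ and the inequalities~\eqref{eq:ineq} of Theorem~\ref{th:main}, one has $(\lambda_1,\dots,\lambda_s,\mu)\in\Gamma_s(\lg)$.
\item For every connected subdiagram $K\subset I$ of infinite type, at least two of the $\lambda_j$ are not orthogonal to $K$.
\end{enumerate}
\end{coro}

If $\lg$ is affine, twisted or not, (ii) means that two of the levels are positive, and we recover Ressayre's theorem. Condition (ii) also holds for regular weights. Hence the inequalities~\eqref{eq:ineq} and the condition $\sum\lambda_j-\mu\in Q\otimes\QQ$ define the closure of $\Gamma_s(\lg)$ in $P_{+,\QQ}^{s+1}$. On the other hand, the conjecture needs the correction~\eqref{eq:weight} as soon as a proper subdiagram has infinite type. For instance, let $\lg=E_{10}$, let $\delta$ be the null root of $E_9\subset E_{10}$, and let $\varpi$ be the fundamental weight orthogonal to $E_9$. For any $\lambda\in P_+$, the triple $(\varpi,\lambda,\varpi+\lambda-\delta)$ satisfies all the inequalities, although $\varpi-\delta\notin\Pi(\varpi)$.

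\bigskip
The list~\eqref{eq:ineq} is infinite in general. Our second result replaces it by an explicit finite list. For $\ul u=(u_1,\dots,u_s)\in W^s$ and $v\in W$, let $n_{\ul u}^v$ be the coefficient of $\epsilon_v$ in the cup product $\epsilon_{u_1}\cdots\epsilon_{u_s}\in\Ho^*(G/B,\ZZ)$. Let $m$ be the largest length of an element of a finite standard parabolic subgroup of $W$, and let $\hgt$ denote the height on $Q$.

\begin{theo}\label{th:finite}
Let $(\lambda_1,\dots,\lambda_s,\mu)\in P_+^{s+1}$ be such that $\beta=\sum\lambda_j-\mu$ lies in $Q$. This tuple belongs to $\Gamma_s(\lg)$ if and only if \eqref{eq:weight} holds and \eqref{eq:ineq} holds for all $i\in I$ and all $(\ul u,v)\in W^{s+1}$ with
$$
n_{\ul u}^v\neq 0\qquad\text{and}\qquad l(v)\leq m\,(1+\hgt\beta).
$$
\end{theo}

\bigskip
The proof in \cite{Res} is an induction on the faces of the cone. It uses two features of the affine case: proper Levi subalgebras are finite dimensional, and the components of a tensor product come in $\delta$-strings \cite{KW}. Neither is available here, and we argue differently, in four steps.

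\bigskip
\noindent{\sc Step 1.} The inequalities of Theorem~\ref{th:main} imply those attached to all nonzero structure constants.

This is Proposition~\ref{prop:deformed}. As in \cite{Belkale,BK,KLM}, the coefficient $1$ reflects the uniqueness of a worst parabolic subgroup. There is no invariant norm with which to define ``worst'', so we perturb the inequalities by a term built from $\rho$.

\bigskip
\noindent{\sc Step 2.} Points of the tensor cone of a Levi subalgebra give points of the tensor cone of $\lg$.

This is Proposition~\ref{prop:lift}, which we prove by folding Littelmann paths.

\bigskip
\noindent{\sc Step 3.} Reduction to finite type.

For $J\subset I$, let $\levi_J\supset\lh$ be the standard Levi subalgebra, $W_J$ its Weyl group, and $W^J$ the set of shortest representatives of $W/W_J$. Set
$$
\cK=\Big\{\gamma\in\sum_{i\in I}\RR_{\geq0}\alpha_i\ :\ \langle\gamma,\alpha_i^\vee\rangle\leq 0\quad\forall i\in I\Big\}.
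$$
Thus $-\gamma$ is dominant for $\gamma\in\cK$. A descent in $G/B$, with at most $\hgt\beta$ moves, gives the following statement.

\begin{theo}\label{th:structure}
Let $(\lambda_1,\dots,\lambda_s,\mu)\in P_{+,\QQ}^{s+1}$ with $\sum\lambda_j-\mu\in Q\otimes\QQ$. The inequalities~\eqref{eq:ineq} of Theorem~\ref{th:main} hold if and only if there exist $J\subset I$ of finite type, a rational $\gamma\in\cK$ orthogonal to $J$, and $(\ul u,v)\in(W^J)^{s+1}$ such that
\begin{equation}\label{eq:certificate}
(u_1\inv\lambda_1,\dots,u_s\inv\lambda_s,\ v\inv\mu+\gamma)\in\Gamma_s(\levi_J).
\end{equation}
\end{theo}

\noindent{\sc Step 4.} Removing $\gamma$.

By Steps 2 and 3, a solution of the inequalities becomes a point of the tensor cone once an extra factor of highest weight $-\gamma$ is allowed. The next theorem takes the place of the $\delta$-strings.

\begin{theo}\label{th:absorb}
Assume that $A$ is indecomposable and not of finite type. Let $\gamma\in\cK$ be rational with support $I$, and assume that at least two of $\lambda_1,\dots,\lambda_s$ are not $W$-invariant. Then
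$$
(\lambda_1,\dots,\lambda_s,-\gamma,\mu)\in\Gamma_{s+1}(\lg)\quad\Longrightarrow\quad(\lambda_1,\dots,\lambda_s,\mu)\in\Gamma_s(\lg).
$$
\end{theo}

We apply it to each connected component of the support of $\gamma$. Condition~\eqref{eq:weight} provides the two non-invariant weights (Lemma~\ref{lem:two}).

\bigskip
The facts about Cartan matrices and the Bruhat order that we need are gathered in Section~\ref{sec:tech}.

\tableofcontents

\section{Weights and tensor cones}\label{sec:notation}

\subsection{Notation}
For $\theta\in Q_\RR=Q\otimes\RR$, we write $\theta=\sum_i[\theta]_i\alpha_i$ and $[\theta]_K=\sum_{i\in K}[\theta]_i\alpha_i$. Thus $[\theta]_i=\langle\theta,\varpi_i^\vee\rangle$. The relation $\chi\geq\chi'$ means that $\chi-\chi'$ lies in $Q_\RR$ and has nonnegative coordinates. We fix an integral weight $\rho$ with $\langle\rho,\alpha_i^\vee\rangle=1$ for all $i$.

Subsets of $I$ are viewed as subdiagrams of the Dynkin diagram, and $\partial K$ is the set of vertices outside $K$ that are joined to $K$. A weight $\chi$ is {\it $J$-dominant} if $\langle\chi,\alpha_i^\vee\rangle\geq0$ for $i\in J$, and {\it $J$-antidominant} if $-\chi$ is $J$-dominant. We set $I(\chi)=\{i:\langle\chi,\alpha_i^\vee\rangle=0\}$. If $\chi$ is in the Tits cone, $\chi^+$ is its dominant conjugate. The Bruhat order, on $W$ or on an orbit $W\lambda$, is written $\bleq$ (see Section~\ref{sec:bruhat}).

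The Lie algebra $\levi_J$ is the product of a Kac-Moody algebra and an abelian one. So the results of Sections~\ref{sec:notation}, \ref{sec:paths} and \ref{sec:absorb} apply to it, with ``dominant'' meaning $J$-dominant.

\subsection{The sets \texorpdfstring{$\Pi(\lambda)$}{Pi}}
Let $\lambda\in P_{+,\QQ}$. A rational weight $\omega$ is {\it nondegenerate for $\lambda$} if $\omega\leq\lambda$ and $\lambda$ is orthogonal to no connected component of the support of $\lambda-\omega$. After clearing denominators, \cite[\S\S11.2--11.3]{Kac} gives the following.

\begin{lemma}\label{lem:Kac}
Every element of $\Pi(\lambda)$ is nondegenerate for $\lambda$. Every dominant weight that is nondegenerate for $\lambda$ lies in $\Pi(\lambda)$. If $\lambda\in P_+$, the set of weights of $L(\lambda)$ is $\Pi(\lambda)\cap(\lambda+Q)$.
\end{lemma}

\begin{lemma}\label{lem:weightnec}
Every point of $\Gamma_s(\lg)$ satisfies \eqref{eq:weight}.
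\end{lemma}

\begin{proof}
After scaling, $L(\mu)\subset L(\lambda_j)\otimes V$, where $V=\bigotimes_{k\neq j}L(\lambda_k)$. A highest weight vector of $L(\mu)$ has a nonzero component along the highest line of $L(\lambda_j)$. Hence $\mu-\lambda_j$ is a weight of $V$, and so is $(\mu-\lambda_j)^+$. The latter is a sum of weights that are nondegenerate for the respective $\lambda_k$, so it is nondegenerate for $\sum_{k\neq j}\lambda_k$. Now apply Lemma~\ref{lem:Kac}.
\end{proof}

\subsection{Elementary properties of the cones}
By the Borel-Weil theorem, the integral tuples with $L(\mu)\subset\bigotimes L(\lambda_j)$ form a semigroup \cite[\S3]{BrownKumar}. Hence $\Gamma_s(\lg)$ is convex, and the integer $N$ in its definition can be replaced by any multiple. Together with complete reducibility, this gives the next two facts, in which $\Gamma_1$ is the diagonal.

\smallskip
\noindent{\it Associativity.} Let $2\leq r\leq s$. Then $(\lambda_1,\dots,\lambda_s,\mu)\in\Gamma_s$ if and only if there is $\nu$ with $(\lambda_1,\dots,\lambda_r,\nu)\in\Gamma_r$ and $(\nu,\lambda_{r+1},\dots,\lambda_s,\mu)\in\Gamma_{s-r+1}$.

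\smallskip
\noindent{\it Products.} Let $M\subset I$. Then $(\lambda_1,\dots,\lambda_s,\sum\lambda_j-\theta)\in\Gamma_s(\levi_M)$ if and only if $\theta$ is an element of $Q\otimes\QQ$ supported on $M$, and $(\lambda_1,\dots,\lambda_s,\sum\lambda_j-[\theta]_K)\in\Gamma_s(\levi_K)$ for each connected component $K$ of $M$.

\section{Using Littelmann's paths}\label{sec:paths}

\subsection{Paths and the tensor cone}
Let $\lambda\in P_{+,\QQ}$. By a {\it path of shape $\lambda$} we mean a continuous piecewise linear map $\pi$ with the following properties. It starts at a rational weight. It moves with successive velocities
$$
\omega_1\bgeq\omega_2\bgeq\cdots\bgeq\omega_r\qquad(\omega_k\in W\lambda)
$$
during positive rational times $t_1,\dots,t_r$. It stays in the dominant chamber. Its {\it duration} is $\sum t_k$.

\begin{lemma}\label{lem:paths}
A triple $(\lambda_1,\lambda_2,\mu)\in P_{+,\QQ}^3$ lies in $\Gamma_2(\lg)$ if and only if there is a path of shape $\lambda_2$ and duration $1$ from $\lambda_1$ to $\mu$.
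\end{lemma}

\begin{proof}
For integral weights, Littelmann's rule \cite{Lit} says that the multiplicity of $L(\mu)$ in $L(\lambda_1)\otimes L(\lambda_2)$ is the number of such paths that satisfy an integrality condition. Namely, at each break time $t$, the two velocities must be joined by a saturated Bruhat chain whose steps $\omega\to s_\alpha\omega$ satisfy $t\langle\omega,\alpha^\vee\rangle\in\ZZ$. For any path $\pi$, the path $N\pi$ satisfies this condition when $N$ is sufficiently divisible.
\end{proof}

\subsection{Folding}
Folding paths into a chamber is a standard tool; see \cite{KM,GR}. We need the following form.

\begin{lemma}\label{lem:fold}
Let $J\subset I$, let $\lambda\in P_{+,\QQ}$, and let $\lambda'\in W\lambda$ be $J$-dominant. Let $\pi$ be a path of shape $\lambda'$ for $\levi_J$ that starts in the Tits cone of $\lg$. Then $\pi^+:t\mapsto\pi(t)^+$ is a path of shape $\lambda$ for $\lg$.
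\end{lemma}

\begin{proof}
The Tits cone is a convex cone containing the velocities, so it contains $\pi$. Each vertex of $\pi$ is negative on only finitely many positive real coroots \cite[Proposition~3.12]{Kac}. We can therefore cut $\pi$ at finitely many rational times into segments, each contained in a closed chamber. Thus $\pi^+$ is piecewise linear, with velocities in $W\lambda$.

Let $t$ be one of these times. Write $\pi^+=w_-\pi$ just before $t$ and $\pi^+=w_+\pi$ just after $t$. Set $p=\pi^+(t)$ and $S=I(p)$, so that $w_+\in W_Sw_-$. The velocities $\eta_0$ and $\eta_q$ of $\pi$ before and after $t$ are joined by a chain $\eta_0,\dots,\eta_q$, possibly with $q=0$. In this chain $\eta_k=s_\alpha\eta_{k-1}$ for a positive real root $\alpha$ of $\levi_J$ with $\langle\eta_{k-1},\alpha^\vee\rangle<0$. Since $\pi(t)$ is $J$-dominant,
$$
\langle p,w_-\alpha^\vee\rangle=\langle\pi(t),\alpha^\vee\rangle\geq0 .
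$$
If this number is positive, then $w_-\alpha$ is a positive root, and $w_-\eta_{k-1}\bgeq w_-\eta_k$. If it is zero, these two weights are $W_S$-conjugate. In both cases $(w_-\eta_{k-1})^S\bgeq(w_-\eta_k)^S$, where the exponent denotes the $S$-dominant conjugate; see~\eqref{eq:proj}. The weight $w_+\eta_q$ is $S$-dominant, because $\pi^+$ remains dominant after $t$. Hence
$$
w_-\eta_0\bgeq(w_-\eta_0)^S\bgeq(w_-\eta_q)^S=w_+\eta_q .
$$
So the velocities of $\pi^+$ decrease.
\end{proof}

In finite type, the next statement is close to the generalizations of the PRV theorem in \cite{MPR}.

\begin{prop}\label{prop:lift}
Let $(\lambda_1,\dots,\lambda_s,\mu)\in\Gamma_s(\levi_J)$, with all $\lambda_j$ in the Tits cone of $\lg$. Then $\mu$ is in the Tits cone, and $(\lambda_1^+,\dots,\lambda_s^+,\mu^+)\in\Gamma_s(\lg)$.
\end{prop}

\begin{proof}
For $s=2$, combine Lemmas~\ref{lem:paths} and \ref{lem:fold}. The general case follows by associativity and induction on $s$.
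\end{proof}

\section{Relative positions and structure constants}

\subsection{Positions}
Let $P$ be the standard parabolic subgroup whose Levi subgroup $L$ has Lie algebra $\levi_J$. Let $B^-$ be the opposite Borel subgroup, and let $U$, $U^-$ be the unipotent parts of $B$, $B^-$. For $w\in W^J$, set $\cX_w=BwP/P$ and $\cX^w=B^-wP/P$. Their closures are
$$
X_w=\bigsqcup_{w'\bleq w}\cX_{w'}\qquad\text{and}\qquad X^w=\bigsqcup_{w'\bgeq w}\cX^{w'} .
$$
The variety $X_v$ is projective, and it meets $X^u$ only if $u\bleq v$. In that case, by \cite[Lemma~7.3.10]{Kumar}, the action of $U\cap uU^-u\inv\simeq\CC^{l(u)}$ gives an open immersion
\begin{equation}\label{eq:KL}
\CC^{l(u)}\times(\cX^u\cap X_v)\longrightarrow X_v .
\end{equation}
In particular, $\cX^u\cap\cX_v$ is smooth of codimension $l(u)$ in $\cX_v$. Pullback to $G/B$ preserves Schubert classes, so for indices in $W^J$ the numbers $n_{\ul u}^v$ are also the structure constants of $\Ho^*(G/P,\ZZ)$.

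A {\it configuration} is a tuple $(g_0,\dots,g_s)\in G^{s+1}$. The {\it position} of $z\in G/P$ is the element $(\ul u(z),v(z))$ of $(W^J)^{s+1}$ defined by
$$
z\in g_0\cX_{v(z)}\cap g_1\cX^{u_1(z)}\cap\dots\cap g_s\cX^{u_s(z)} .
$$
It depends only on the cosets $g_0B$ and $g_jB^-$. It does not change when $z$ and the configuration are translated by the same element of $G$. If $z$ is the image of $y\in G/B$, its position is that of $y$ reduced modulo $W_J$.

Set $B_L=B\cap L$ and $B_L^-=B^-\cap L$, and identify $P/B$ with $L/B_L$.

\begin{lemma}\label{lem:fibre}
Assume that $P/P$ has position $(\ul u,v)$. Write $g_0\in p_0\dot v\inv B$ and $g_j\in p_j\dot u_j\inv B^-$ for $j\geq1$, with $p_j\in P$. Let $l_j\in L$ be the Levi component of $p_j$. If $y\in P/B$ lies in $l_0B_L\tilde vB_L/B_L$ and in each $l_jB_L^-\tilde u_jB_L/B_L$, then $v(y)=v\tilde v$ and $u_j(y)=u_j\tilde u_j$.
\end{lemma}

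\begin{proof}
The kernel of $P\to L$ acts trivially on $P/B$, so $p_j\inv y=l_j\inv y$. It remains to note that $vB_Lv\inv\subset B$ and $u_jB_L^-u_j\inv\subset B^-$, since $v$ and $u_j$ are in $W^J$.
\end{proof}

\subsection{General configurations}
Let $d\geq0$. We call a configuration {\it $d$-general} if $g_0=e$, if $g_1,\dots,g_s\in U$, and if the following holds. For every $J$ and every $(\ul u,v)\in(W^J)^{s+1}$ with $l(v)\leq d$, the subvarieties $g_j(\cX^{u_j}\cap\cX_v)$ meet transversally in $\cX_v$.

Such configurations exist by Kleiman's theorem. Indeed, finitely many Schubert varieties are involved. The group $U$ acts on them through a connected unipotent algebraic group, and it is transitive on each cell.

Set $\cS=\{(\ul u,v)\in W^{s+1}:n_{\ul u}^v\neq0\}$. For $s=2$, assertion (ii) below is proved in \cite[Section~4]{Res} by K-theory.

\begin{lemma}\label{lem:general}
Fix a $d$-general configuration. Let $(\ul u,v)\in(W^J)^{s+1}$ with $l(v)\leq d$, and let $Y\subset G/P$ be the set of points with position $(\ul u,v)$.
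\begin{enumerate}
\item If $Y\neq\emptyset$, then $u_j\bleq v$ for all $j$, and $Y$ has pure dimension $l(v)-\sum l(u_j)$.
\item If $l(v)=\sum l(u_j)$, then $Y$ has exactly $n_{\ul u}^v$ points.
\item If $P=B$ and $Y\neq\emptyset$, there is $(\ul u',v')\in\cS$ with $v'\bleq v$ and $u'_j\bgeq u_j$ for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (i) follows from the definitions.

For (ii), we may assume that all $u_j\bleq v$, since otherwise both numbers vanish. For $Z$ closed in $X_v$, write $\Ho^k_Z=\Ho^k(X_v,X_v-Z;\ZZ)$. Let $u\bleq v$. By \eqref{eq:KL}, the cohomology with supports in a stratum $\cX^{u'}\cap X_v$ vanishes in degrees less than $2l(u')$. By induction on the strata, $\Ho^k_{(X^u-\cX^u)\cap X_v}=0$ for $k\leq2l(u)+1$. So the Thom class of the factor $\CC^{l(u)}$ in \eqref{eq:KL} extends to a class $\tau_u\in\Ho^{2l(u)}_{X^u\cap X_v}$. Its image in $\Ho^*(X_v,\ZZ)$ takes the value $1$ on $[X_u]$. It vanishes on the other Schubert varieties of dimension $l(u)$, since they miss $X^u$. This image is therefore the restriction of $\epsilon_u$.

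The elements $g_j$ act trivially on $\Ho^*(X_v,\ZZ)$. Hence $n_{\ul u}^v$ is the value on $[X_v]$ of the product of the translated classes $g_j\tau_{u_j}$. This product is supported on $X_v\cap\bigcap g_jX^{u_j}$, which equals $Y$ by (i). By transversality, each point of $Y$ contributes $1$.

For (iii), choose $y\in X_v\cap\bigcap g_jX^{u_j}$ with $l(v(y))$ minimal, and let $(\ul u',v')$ be its position. The projective variety $X_{v'}\cap\bigcap g_jX^{u_j}$ lies in the affine space $\cX_{v'}$, so it is finite. By (i), $l(v')=\sum l(u'_j)$, and by (ii), $n_{\ul u'}^{v'}\neq0$.
\end{proof}

\section{The inequalities}\label{sec:ineq}

\subsection{The function \texorpdfstring{$\beta$}{beta}}
In this section and the next, we fix $(\lambda_1,\dots,\lambda_s,\mu)\in P_{+,\QQ}^{s+1}$ such that $\beta=\sum\lambda_j-\mu$ lies in $Q\otimes\QQ$. For $(\ul u,v)\in W^{s+1}$, set
$$
\beta(\ul u,v)=\sum_ju_j\inv\lambda_j-v\inv\mu\ \in Q\otimes\QQ .
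$$
Inequality~\eqref{eq:ineq} reads $[\beta(\ul u,v)]_i\geq0$. The theorem of Brown and Kumar \cite[Theorem~1.1]{BrownKumar} states that
\begin{equation}\label{eq:nec}
(\lambda_1,\dots,\lambda_s,\mu)\in\Gamma_s(\lg)\quad\Longrightarrow\quad\beta(\ul u,v)\geq0\quad\forall(\ul u,v)\in\cS .
\end{equation}
Since the weights are dominant,
\begin{equation}\label{eq:monotone}
v'\bleq v\ \text{ and }\ u'_j\bgeq u_j\ \forall j\quad\Longrightarrow\quad\beta(\ul u,v)\geq\beta(\ul u',v').
\end{equation}

Given a configuration and $y\in G/B$, we write $\beta(y)=\beta(\ul u(y),v(y))$. The coordinate $[\beta(y)]_i$ depends only on the position of the image of $y$ in $G/P_i$.

\begin{lemma}\label{lem:convex}
For any configuration, $g\in G$ and $w\in W$, we have
$$\beta(g\dot wB/B)\geq w\inv\beta(gB/B).$$
\end{lemma}

\begin{proof}
We may assume that the weights are integral. Set $y=gB/B$ and $y'=g\dot wB/B$. Let $e_\mu$ be a highest weight vector of $L(\mu)$. Since $g\inv g_0\in Bv(y)\inv B$, the weight $v(y)\inv\mu$ is the least element of the set of weights occurring in $g\inv g_0e_\mu$. Replacing $g$ by $g\dot w$ transforms this set by $w\inv$. Hence $v(y')\inv\mu\leq w\inv v(y)\inv\mu$.

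The same argument, applied to $g\inv g_j\in Bu_j(y)\inv B^-$ and to a lowest weight vector of the restricted dual of $L(\lambda_j)$, gives $u_j(y')\inv\lambda_j\geq w\inv u_j(y)\inv\lambda_j$.
\end{proof}

\subsection{The deformed product is enough}
The ring $(\Ho^*(G/P_i,\ZZ),\odot_0)$ is the graded ring associated with the filtration in which $\epsilon_w$ has degree $[\rho-w\inv\rho]_i$; see \cite[Section~7]{Res}. So the coefficient of $\epsilon_v$ in $\epsilon_{u_1}\odot_0\cdots\odot_0\epsilon_{u_s}$ is $n_{\ul u}^v$ if
\begin{equation}\label{eq:BKcond}
[\rho-v\inv\rho]_i=\sum_j[\rho-u_j\inv\rho]_i ,
\end{equation}
and it is zero otherwise.

Recall that $\rho-w\inv\rho$ is the sum of the $l(w)$ positive roots that $w$ makes negative. Its height is thus at least $l(w)$, and its $i$-th coordinate vanishes only for $w\in W_{P_i}$.

\begin{prop}\label{prop:deformed}
If the inequalities~\eqref{eq:ineq} of Theorem~\ref{th:main} hold, then $\beta(\ul u,v)\geq0$ for all $(\ul u,v)\in\cS$.
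\end{prop}

\begin{proof}
For rational $t\geq0$, set
$$
\beta_t(\ul u,v)=\beta(\ul u,v)+t(\rho-v\inv\rho).
$$
This amounts to replacing $\mu$ by $\mu+t\rho$ and adding the constant $t\rho$. So \eqref{eq:monotone} holds for $\beta_t$, and the proof of Lemma~\ref{lem:convex} gives
\begin{equation}\label{eq:strict}
\beta_t(g\dot wB/B)\geq w\inv\beta_t(gB/B)+t(\rho-w\inv\rho).
\end{equation}

Let $(\ul u,v)\in\cS$. If $[\rho-v\inv\rho]_i=0$, then $v$ and the $u_j\bleq v$ lie in $W_{P_i}$. In that case $[\beta(\ul u,v)]_i=[\beta]_i$, which is nonnegative by the inequality attached to $(e,\dots,e)$. Hence, for each $d$, there is a least $t_d\geq0$ such that $\beta_{t_d}\geq0$ on the finite set $\{(\ul u,v)\in\cS:l(v)\leq d\}$. The sequence $t_d$ is rational and nondecreasing.

Suppose that $t_{d_0}>0$ for some $d_0$. We will produce an inequality of Theorem~\ref{th:main} that fails. Choose $d\geq\max(d_0,3\hgt(\beta)/t_{d_0})$, set $t=t_d$, and fix a $d$-general configuration. By Lemma~\ref{lem:general}(iii) and \eqref{eq:monotone},
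\begin{equation}\label{eq:ball}
\beta_t(y)\geq0\qquad\text{for all $y\in G/B$ with }l(v(y))\leq d .
\end{equation}
By the minimality of $t$ and Lemma~\ref{lem:general}(ii), some such $y$ and some $i$ satisfy $[\beta_t(y)]_i=0$ and $[\beta(y)]_i<0$. Set $P=P_i$ and $J=I-\{i\}$. Let $z$ be the image of $y$ in $G/P$, and let $(\ul u,v)\in(W^J)^{s+1}$ be its position. Inequality~\eqref{eq:ineq} fails for $(i,\ul u,v)$. It remains to prove that $n_{\ul u}^v=1$ and that \eqref{eq:BKcond} holds.

\medskip\noindent
{\it The length of $v$ is at most $d/3$.}
Let $y_0\in G/B$ be the point above $z$ with $v(y_0)=v$. Then $\beta_t(y_0)$ is nonnegative and supported on $J$. As $v\in W^J$, we get
\begin{equation}\label{eq:bound}
0\leq v\beta_t(y_0)=\beta-\sum_j\big(\lambda_j-vu_j(y_0)\inv\lambda_j\big)-t(\rho-v\rho).
\end{equation}
Taking heights gives $t\,l(v)\leq\hgt\beta$, and so $3l(v)\leq d$.

\medskip
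Translate the configuration so that $y_0=B/B$. It can then be written $(\dot v\inv,p_1\dot u_1\inv,\dots,p_s\dot u_s\inv)$ with $p_j\in P$. Let $l_j$ be the Levi component of $p_j$, and consider also the {\it Levi configuration} $(\dot v\inv,l_1\dot u_1\inv,\dots,l_s\dot u_s\inv)$. By Lemma~\ref{lem:fibre}, each point of $P/B$ has the same position for the two configurations.

\medskip\noindent
{\it For either configuration, $z=P/P$ is the only point with position $(\ul u,v)$.}
Let $z'$ be such a point, and let $y'$ be the point above it with $v(y')=v$. Then $y'\in\dot v\inv BvB/B$, so $y'$ lies in a Bruhat cell of dimension at most $2l(v)$. Write $y'=b\dot x\dot wB/B$, with $b\in B$, $x\in W_J$, $w\inv\in W^J$ and $l(x)\leq2l(v)$.

The point $y''=b\dot xB/B$ lies in $P/B$, and $v(y'')=vx$ has length at most $d$. By \eqref{eq:ball}, $\beta_t(y'')$ is nonnegative for either configuration, and it is supported on $J$. Hence $w\inv\beta_t(y'')\geq0$. Now \eqref{eq:strict} gives
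$$
0=[\beta_t(y')]_i\geq t\,[\rho-w\inv\rho]_i .
$$
Therefore $w\in W_J$, and $z'=z$.

\medskip\noindent
{\it Conclusion.} This last part is the Levi movability argument of \cite{BK} and \cite[Section~7.3]{Res}. Let $\lnil^\pm$ be the sums of the positive and of the negative root spaces. Let $\lu^-$ be the sum of the root spaces on which $\varpi_i^\vee$ is negative. Set
$$
\lnil_v=\lnil^-\cap\Ad(\dot v\inv)\lnil^+\subset\lu^-,\qquad
\mathfrak m_j=\Ad(l_j)\big(\lu^-\cap\Ad(\dot u_j\inv)\lnil^-\big)\subset\lu^- .
$$
Then $\dim\lnil_v=l(v)$ and $\dim\lu^-/\mathfrak m_j=l(u_j)$. Consider the natural map
$$
\Theta:\lnil_v\longrightarrow\bigoplus_j\lu^-/\mathfrak m_j ,
$$
and let $\xi$ be in its kernel. The element $\exp\xi$ belongs to the finite dimensional unipotent group $U^-\cap v\inv Uv$, which acts simply transitively on $\dot v\inv\cX_v$. Let $f$ be a lowest weight vector of the restricted dual of $L(\rho)$; the stabilizer of $\CC f$ is $B^-$. The vector $l_j\dot u_j\inv f$ is killed by $\xi$, so $\exp\xi\in l_j\dot u_j\inv B^-\dot u_jl_j\inv$. Thus $\exp(\xi)z$ has position $(\ul u,v)$ for the Levi configuration. It equals $z$, and so $\xi=0$.

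Hence $\Theta$ is injective. By Lemma~\ref{lem:general}(i), $\sum l(u_j)\leq l(v)$. So equality holds, and $\Theta$ is an isomorphism. It commutes with the adjoint action of $\varpi_i^\vee$, and comparing traces gives \eqref{eq:BKcond}. Finally, Lemma~\ref{lem:general}(ii) and the uniqueness of $z$ for the general configuration give $n_{\ul u}^v=1$.
\end{proof}

\begin{NB}
Suppose that the $\lambda_j$ are integral and regular. Since $\sum l(u_j(y_0))\leq l(v)$, inequality~\eqref{eq:bound} gives $(s-1)\,l(v)\leq\hgt\beta$. For such weights, Theorem~\ref{th:main} therefore only needs the inequalities with $l(v)\leq\hgt(\beta)/(s-1)$.
\end{NB}

\section{Reduction to a Levi subalgebra of finite type}\label{sec:descent}

\subsection{The largest minorant in \texorpdfstring{$\cK$}{K}}
Let $\theta\in Q$ with $\theta\geq0$. The condition $\langle\gamma,\alpha_i^\vee\rangle\leq0$ reads
$$
2[\gamma]_i\leq\sum_{k\neq i}|\langle\alpha_k,\alpha_i^\vee\rangle|\,[\gamma]_k ,
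$$
and it is preserved by coordinatewise suprema. So $\{\gamma\in\cK:\gamma\leq\theta\}$ has a greatest element $\gamma(\theta)$. Let $J(\theta)$ be the support of $\theta-\gamma(\theta)$, and set
$$
h(\theta)=\sum_i\big\lceil[\gamma(\theta)]_i\big\rceil\ \in\{0,\dots,\hgt\theta\}.
$$

\begin{lemma}\label{lem:minorant}
\begin{enumerate}
\item The set $J(\theta)$ has finite type. The element $\gamma(\theta)$ is rational and orthogonal to $J(\theta)$.
\item Let $\theta'\in Q$ be nonnegative, with the same coordinates as $\theta$ outside $J(\theta)$. If $\theta'\not\geq\gamma(\theta)$, then $h(\theta')<h(\theta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\gamma=\gamma(\theta)$ and $J=J(\theta)$. If $\langle\gamma,\alpha_i^\vee\rangle<0$ for some $i\in J$, then $\gamma+\varepsilon\alpha_i$ contradicts maximality for small $\varepsilon>0$. If $J$ had a component of infinite type, we could likewise add a small multiple of the element given by Lemma~\ref{lem:Vinberg}(ii). So $\gamma$ is orthogonal to $J$, and $J$ has finite type. The Cartan matrix of $J$ is invertible, and $\gamma$ has integral coordinates outside $J$. Hence $\gamma$ is rational.

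Write $\gamma'=\gamma(\theta')$ and $J'=J(\theta')$. The element $\gamma-\gamma'$ is $J$-dominant and has nonnegative coordinates outside $J$. By Lemma~\ref{lem:Vinberg}(i), $\gamma'\leq\gamma$. Moreover $\gamma'\neq\gamma$, because $\gamma'\leq\theta'$. Now $\gamma'-\gamma$ is $J'$-dominant and is not nonnegative. By the same lemma, some $i\notin J'$ satisfies $[\gamma']_i<[\gamma]_i$. As $[\gamma']_i=[\theta']_i$ is an integer, $h(\theta')<h(\theta)$.
\end{proof}

\subsection{The descent}
We use the description of the finite dimensional tensor cone in the following form (see \cite{BS} or \cite[Theorem~22]{BK}). Let $J$ have finite type, and let $\lambda'_1,\dots,\lambda'_s,\mu'$ be rational $J$-dominant weights. Suppose that
\begin{equation}\label{eq:finitetype}
\sum_j\tilde u_j\inv\lambda'_j-\tilde v\inv\mu'\in\sum_{i\in J}\QQ_{\geq0}\alpha_i
\end{equation}
whenever $\epsilon_{\tilde v}$ occurs in $\epsilon_{\tilde u_1}\cdots\epsilon_{\tilde u_s}\in\Ho^*(L/B_L,\ZZ)$. Then $(\lambda'_1,\dots,\lambda'_s,\mu')\in\Gamma_s(\levi_J)$.

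\begin{prop}\label{prop:descent}
Assume that $\lambda_1,\dots,\lambda_s,\mu$ are integral, that $\beta\in Q$ and that $\beta\geq0$. Set $d=m(1+\hgt\beta)$, and assume that $\beta(\ul u,v)\geq0$ for all $(\ul u,v)\in\cS$ with $l(v)\leq d$.

Then \eqref{eq:certificate} holds for some $J$ of finite type, some rational $\gamma\in\cK$ orthogonal to $J$, and some $(\ul u,v)\in(W^J)^{s+1}$ with $u_j\bleq v$ for all $j$.
\end{prop}

\begin{proof}
Fix a $d$-general configuration. Each $\beta(y)$ lies in $Q$. By Lemma~\ref{lem:general}(iii) and \eqref{eq:monotone}, it is nonnegative when $l(v(y))\leq d$.

We construct points $y_r\in G/B$ such that
$$
l(v(y_r))\leq mr,\qquad\beta(y_r)\geq0,\qquad h(\beta(y_r))\leq\hgt\beta-r .
$$
Start with $y_0=B/B$, for which $\beta(y_0)=\beta$. Given $y_r$, set $\gamma=\gamma(\beta(y_r))$ and $J=J(\beta(y_r))$. Let $P$ be the parabolic subgroup attached to $J$, and let $R$ be the fiber of $G/B\to G/P$ through $y_r$. Note that $r\leq\hgt\beta$. So each $y\in R$ satisfies $l(v(y))\leq m(r+1)\leq d$, and hence $\beta(y)\geq0$. Outside $J$, the coordinates of $\beta(y)$ are those of $\beta(y_r)$, which are those of $\gamma$. If some $y\in R$ satisfies $\beta(y)\not\geq\gamma$, Lemma~\ref{lem:minorant}(ii) allows us to take $y_{r+1}=y$.

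Since $h\geq0$, the construction stops. At the last stage,
\begin{equation}\label{eq:stop}
\beta(y)-\gamma\in\sum_{i\in J}\QQ_{\geq0}\alpha_i\qquad\text{for all }y\in R .
\end{equation}
Let $(\ul u,v)$ be the position of the point of $G/P$ below $R$. By Lemma~\ref{lem:general}(i), $u_j\bleq v$. The weights $\lambda'_j=u_j\inv\lambda_j$ and $\mu'=v\inv\mu+\gamma$ are $J$-dominant, and we check \eqref{eq:finitetype} for them.

Translate so that $R=P/B$. If $\epsilon_{\tilde v}$ occurs in $\epsilon_{\tilde u_1}\cdots\epsilon_{\tilde u_s}$, then arbitrary translates of the subvarieties $X_{\tilde v},X^{\tilde u_1},\dots,X^{\tilde u_s}$ of $L/B_L$ have a common point. By Lemma~\ref{lem:fibre}, there is $y\in R$ with $v(y)\bleq v\tilde v$ and $u_j(y)\bgeq u_j\tilde u_j$. Since $W_J$ fixes $\gamma$, \eqref{eq:monotone} gives
$$
\sum_j\tilde u_j\inv\lambda'_j-\tilde v\inv\mu'=\beta(u_1\tilde u_1,\dots,u_s\tilde u_s,v\tilde v)-\gamma\ \geq\ \beta(y)-\gamma ,
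$$
with equality of the coordinates outside $J$. So \eqref{eq:finitetype} follows from \eqref{eq:stop}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:structure}]
If the inequalities hold, clear denominators and apply Propositions~\ref{prop:deformed} and \ref{prop:descent}.

Conversely, assume \eqref{eq:certificate}. Since $\gamma$ is a character of $\levi_J$, it can be rewritten as
\begin{equation}\label{eq:extra}
(u_1\inv\lambda_1,\dots,u_s\inv\lambda_s,-\gamma,\ v\inv\mu)\in\Gamma_{s+1}(\levi_J).
\end{equation}
By Proposition~\ref{prop:lift}, $(\lambda_1,\dots,\lambda_s,-\gamma,\mu)\in\Gamma_{s+1}(\lg)$. Apply \eqref{eq:nec} to this tuple, with the Weyl group element $e$ on the extra factor. We get $\beta(\ul u',v')\geq\gamma\geq0$ for all $(\ul u',v')\in\cS$.
\end{proof}

\section{Removing an imaginary factor}\label{sec:absorb}

This section contains the proof of Theorem~\ref{th:absorb}. We may suppose that $\lambda_1$ and $\lambda_2$ are not $W$-invariant. By associativity, it suffices to treat $s=2$. By associativity again, there is $\lambda'_1\in P_{+,\QQ}$ such that $(\lambda_1,-\gamma,\lambda'_1)$ and $(\lambda'_1,\lambda_2,\mu)$ lie in $\Gamma_2(\lg)$. By Lemma~\ref{lem:weightnec},
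\begin{equation}\label{eq:zeta}
\lambda_1-\lambda'_1\ \text{ lies in the convex hull of }W\gamma .
\end{equation}
Fix a path $\pi$ of shape $\lambda_2$ and duration $1$ from $\lambda'_1$ to $\mu$, and let $\omega_0$ be its first velocity. The idea is to replace a short initial piece of $\pi$ by a much faster one, starting from $\lambda_1$.

\subsection{The affine case}
Here $\gamma$ is a positive multiple of $\delta$, and $\lambda'_1=\lambda_1-\gamma$. In the untwisted case the result follows from \cite{KW}; the argument below covers all affine types.

The path $\pi+\gamma$ goes from $\lambda_1$ to $\mu+\gamma$. By convexity, it suffices to show that $(\lambda_1,\lambda_2,\mu+\gamma-r\delta)\in\Gamma_2(\lg)$ for some arbitrarily large values of $r$.

Let $c$ be the canonical central element. By \cite[\S6.5]{Kac}, $W$ contains translations $t_\eta$, for $\eta$ in a nonzero lattice, such that
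$$
t_\eta\chi\equiv\chi+\langle\chi,c\rangle\eta\pmod{\QQ\delta}
$$
for rational $\chi$. This lattice meets $\QQ\delta$ only in $0$. Let $\varepsilon$ be the duration of the first segment of $\pi$, and set $b=\lambda_1+\varepsilon\omega_0$. Both levels are positive, so $\kappa=\varepsilon\langle\lambda_2,c\rangle/\langle b,c\rangle$ lies in $(0,1)$. Fix $\eta\neq0$ such that $\eta$ and $\kappa\eta$ are in the lattice. For $N\geq1$, there is $r_N\in\QQ$ with
$$
\lambda_1+\varepsilon\,t_{N\eta}\omega_0=t_{N\kappa\eta}b-r_N\delta .
$$
Fold the segment from $\lambda_1$ to this point, using Lemma~\ref{lem:fold} with $J=\emptyset$. We obtain a path $\pi_N$ of shape $\lambda_2$ and duration $\varepsilon$ from $\lambda_1$ to $b-r_N\delta$. Its last velocity $\omega_N$ lies in $W_{I(b)}\,t_{N(1-\kappa)\eta}\,\omega_0$. As $W_{I(b)}$ is finite, $\omega_N$ eventually leaves every finite subset of $W\lambda_2$.

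By Lemma~\ref{lem:affinebruhat}, $\omega_N\bgeq\omega_0$ for large $N$. So $\pi_N$, followed by the restriction of $\pi+\gamma-r_N\delta$ to $[\varepsilon,1]$, is a path. Hence $(\lambda_1,\lambda_2,\mu+\gamma-r_N\delta)\in\Gamma_2(\lg)$. Finally, each velocity $\omega$ of $\pi_N$ satisfies $\omega\bgeq\omega_N$, and thus $\omega\leq\omega_N$. This gives $r_N\delta\geq\varepsilon(\omega_0-\omega_N)$, so $r_N\to+\infty$.\qed

\subsection{Limit directions}
For the rest of the section, $A$ is indefinite.

A sequence $(\omega_n)$ in $W\lambda_2$ is {\it cofinal} if each $\omega\in W\lambda_2$ satisfies $\omega\bleq\omega_n$ for all large $n$. A cofinal sequence {\it approximates} a nonzero $\zeta\in\lh^*_\RR$ if $-\varepsilon_n\omega_n\to\zeta$ for some positive rational numbers $\varepsilon_n\to0$. In that case $\zeta=\lim\varepsilon_n(\lambda_2-\omega_n)\geq0$. Let $E\subset Q_\RR$ be the set of all such $\zeta$. It is stable under positive scalars. Let $Z$ be the convex cone generated by $E$.

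The next lemma is a variant, for cofinal sequences, of known properties of the imaginary cone; compare \cite{Dyer,DHR}.

\begin{lemma}\label{lem:Z}
The set $E$ is $W$-stable and spans $Q_\RR$. The element $\gamma$ lies in the interior of $Z$ in $Q_\RR$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cofinal}, $W\lambda_2$ is infinite and contains a cofinal sequence $(\omega_n)$. Then $\hgt(\lambda_2-\omega_n)\to\infty$. Normalizing and extracting a subsequence, we see that $E\neq\emptyset$. Lemma~\ref{lem:cofinal}(iii) with $J=\{i\}$ shows that $s_iE=E$.

By Lemma~\ref{lem:Vinberg}(iii), no element of $E$ is orthogonal to $I$. The span of $E$ is $W$-stable, so it contains a simple root. Since $I$ is connected, it contains all of them.

Thus $Z$ has nonempty interior, and we can choose a nonzero $\zeta_0\in Z\cap Q$ of minimal height. Comparing $\zeta_0$ with $s_i\zeta_0$ shows that $-\zeta_0$ is dominant. It is not orthogonal to $I$, by Lemma~\ref{lem:Vinberg}(iii). Let $\gamma'\in\cK$ be rational with support $I$. For $N\geq1$, the weight $-\zeta_0-N\gamma'$ is dominant and nondegenerate for $-\zeta_0$. By Lemma~\ref{lem:Kac}, it lies in $\Pi(-\zeta_0)\subset-Z$. Hence $\gamma'\in\overline Z$. Such elements $\gamma'$ are dense in the rational polyhedral cone $\cK$, so $\cK\subset\overline Z$.

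Since $\gamma$ has support $I$, Lemma~\ref{lem:Vinberg}(iii) shows that $J=I(\gamma)$ has finite type. The finite group $W_J$ fixes $\gamma$. So if $\theta\in Q_\RR$ is close to $\gamma$, its $J$-antidominant $W_J$-conjugate is also close to $\gamma$, and belongs to $\cK$. Therefore $\gamma$ is interior to $\overline Z$, and hence to the convex set $Z$.
\end{proof}

We also need directions with which to leave a wall, or to reach one.

\begin{lemma}\label{lem:wall}
Let $\emptyset\neq J\subsetneq I$. Some $\zeta\in E$ that is not orthogonal to $J$ is approximated by a sequence of $J$-dominant weights. If $J$ has finite type, the same holds with $J$-antidominant weights.
\end{lemma}

\begin{proof}
Let $K$ be a connected component of $J$. We choose $\zeta'\in E$ as follows, using that $E$ spans $Q_\RR$. If $K$ has finite type, we take $\zeta'$ not orthogonal to $K$. Otherwise we pick $k\in\partial K$, so that $k\notin J$, and take $\zeta'$ with $[\zeta']_k>0$.

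Write $\zeta'=\lim\varepsilon_n(\lambda_2-\omega_n)$ with $(\omega_n)$ cofinal. The $J$-dominant conjugates $\omega_n^J$ form a cofinal sequence, by Lemma~\ref{lem:cofinal}(iii). Moreover $0\leq\lambda_2-\omega_n^J\leq\lambda_2-\omega_n$. So, along a subsequence, $\varepsilon_n(\lambda_2-\omega_n^J)$ has a limit $\zeta\geq0$.

If $K$ has finite type, the restrictions of $\omega_n^J$ and $\omega_n$ to the span of the coroots of $K$ are conjugate under the finite group $W_K$. Hence $\zeta$ is not orthogonal to $K$. If $K$ has infinite type, then $[\zeta]_k=[\zeta']_k>0$, and Lemma~\ref{lem:Vinberg}(iii) gives the same conclusion. In particular $\zeta\neq0$, and the first assertion holds.

For the second, apply the longest element of $W_J$ to $\zeta$ and to the $\omega_n^J$.
\end{proof}

\subsection{The indefinite case}
Set $\zeta=\lambda_1-\lambda'_1$. By \eqref{eq:zeta} and Lemma~\ref{lem:Z}, $\zeta$ is interior to $Z$; in particular its support is $I$. As $\zeta$ is $I(\lambda'_1)$-dominant, Lemma~\ref{lem:Vinberg}(iii) shows that $I(\lambda'_1)$ has finite type.

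\medskip\noindent
{\sc A polygon.} We construct $\zeta_1,\dots,\zeta_r\in E$, each with an approximating sequence, such that the $\zeta_k$ span $Q_\RR$ and have sum $\zeta$. The points
$$
a_k=\lambda_1-\zeta_1-\dots-\zeta_k\qquad(0\leq k\leq r)
$$
will be dominant, with the following property.

\smallskip\noindent
$(*)$ If $i\in I(a_k)$, then either the sequences attached to $\zeta_1,\dots,\zeta_k$ are all nonnegative on $\alpha_i^\vee$, or those attached to $\zeta_{k+1},\dots,\zeta_r$ are all nonpositive on $\alpha_i^\vee$.

\smallskip
We first leave the walls through $a_0=\lambda_1$. The set $I(a_0)$ is proper, since $\lambda_1$ is not $W$-invariant. If it is nonempty, let $\zeta_1$ be a small multiple of the element given by the first assertion of Lemma~\ref{lem:wall} for $J=I(a_0)$. Then $a_1$ is dominant and $I(a_1)\subsetneq I(a_0)$. Repeating this, we reach a regular dominant point $a$, as close to $\lambda_1$ as we wish.

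Next we work backwards from $a_r=\lambda'_1$ in the same way, with the second assertion of Lemma~\ref{lem:wall}. We reach a regular dominant point $a'$, as close to $\lambda'_1$ as we wish. Property $(*)$ holds at all these vertices, because the sets $I(a_k)$ are nested along each of the two pieces.

We may assume that $a-a'$ is interior to $Z$. It is then a sum $\xi_1+\dots+\xi_q$ of elements of $E$ that span $Q_\RR$. Join $a$ to $a'$ by repeating $N$ times the steps $-\xi_1/N,\dots,-\xi_q/N$. The new vertices are within $O(1/N)$ of the segment $[a,a']$. For large $N$ they are regular dominant, and the polygon is complete.

\medskip\noindent
{\sc From the polygon to a path.} Choose $\omega_r,\omega_{r-1},\dots,\omega_1$, in this order, far out in the sequences attached to $\zeta_r,\dots,\zeta_1$. By cofinality, we can arrange that
$$
\omega_1\bgeq\dots\bgeq\omega_r\bgeq\omega_0 .
$$
We can also make the corresponding scalars $\varepsilon_k$ and the errors $\varepsilon_k\omega_k+\zeta_k$ as small as we wish. The vectors $\varepsilon_k(\omega_0-\omega_k)$ are rational points of $Q_\RR$ close to the $\zeta_k$. Since the $\zeta_k$ span $Q_\RR$ and their sum $\zeta$ is rational, there are rational numbers $t_k$, with $t_k/\varepsilon_k$ close to $1$, such that
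$$
\sum_{k=1}^rt_k(\omega_0-\omega_k)=\zeta .
$$
We may assume that $\varepsilon=\sum t_k$ is smaller than the duration of the first segment of $\pi$. Set $b_k=\lambda_1+t_1\omega_1+\dots+t_k\omega_k$. Then
$$
b_r=\lambda_1-\zeta+\varepsilon\omega_0=\pi(\varepsilon).
$$

We claim that each $b_k$ is dominant. If $i\notin I(a_k)$, then $\langle b_k,\alpha_i^\vee\rangle>0$, because $b_k$ is close to $a_k$. If $i\in I(a_k)$, we use $(*)$ and one of the two expressions
$$
b_k=\lambda_1+\sum_{p\leq k}t_p\omega_p=\pi(\varepsilon)-\sum_{p>k}t_p\omega_p .
$$
So the broken line $b_0,\dots,b_r$, followed by the restriction of $\pi$ to $[\varepsilon,1]$, is a path of shape $\lambda_2$ and duration $1$ from $\lambda_1$ to $\mu$. By Lemma~\ref{lem:paths}, this proves Theorem~\ref{th:absorb}.\qed

\section{The main result}

\subsection{The role of the weight condition}

\begin{lemma}\label{lem:two}
Let $(\lambda_1,\dots,\lambda_s,\mu)\in P_{+,\QQ}^{s+1}$ satisfy \eqref{eq:weight}. Let $K\subset I$ be connected of infinite type, and let $(\ul u,v)\in(W^K)^{s+1}$ with $u_j\bleq v$ for all $j$. Assume that
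$$
[\beta(\ul u,v)]_{\partial K}=0\qquad\text{and}\qquad[\beta(\ul u,v)]_K\neq0 .
$$
Then at least two of the weights $u_j\inv\lambda_j$ are not orthogonal to $K$.
\end{lemma}

\begin{proof}
Suppose not. After renumbering, $u_j\inv\lambda_j$ is orthogonal to $K$ for all $j\geq2$. Set $\Lambda=\lambda_2+\dots+\lambda_s$ and
$$
\theta_0=\Lambda-v\inv(\mu-\lambda_1),\quad
\theta_1=u_1\inv\lambda_1-v\inv\lambda_1,\quad
\theta_j=\lambda_j-u_j\inv\lambda_j\ \ (j\geq2).
$$
These elements are nonnegative: $\theta_0$ by \eqref{eq:weight}, and $\theta_1$ because $u_1\bleq v$. Moreover
$$
\beta(\ul u,v)=\theta_0+\theta_1-\sum_{j\geq2}\theta_j .
$$
We reach a contradiction by showing that $[\theta_j]_K=0$ for all $j\geq0$.

Let $j\geq2$. On the coroots of $K$, the element $\theta_j$ agrees with $\lambda_j$, so it is $K$-dominant. By Lemma~\ref{lem:Vinberg}(iii), $[\theta_j]_{\partial K}=0$ and $\lambda_j$ is orthogonal to $K$. A component of the support of $\theta_j$ that meets $K$ would then lie in $K$. This is excluded, since $u_j\inv\lambda_j$ is nondegenerate for $\lambda_j$. So $[\theta_j]_K=0$.

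It follows that $[\theta_0]_{\partial K}=[\theta_1]_{\partial K}=0$ and that $\Lambda$ is orthogonal to $K$. By \eqref{eq:weight}, $v\inv(\mu-\lambda_1)$ is nondegenerate for $\Lambda$. As before, $[\theta_0]_K=0$.

Finally, $v\inv\lambda_1$ is obtained from $u_1\inv\lambda_1$ by a chain of reflections, each subtracting a positive multiple of a positive root. These roots have connected supports that avoid $\partial K$. Each is thus supported on $K$ or on $K'=I-(K\cup\partial K)$. Hence $v\inv\lambda_1=xx'u_1\inv\lambda_1$, with $x\in W_K$ and $x'\in W_{K'}$. The weights $v\inv\lambda_1$ and $x'u_1\inv\lambda_1$ are $K$-dominant and $W_K$-conjugate, so they are equal. Thus $\theta_1$ is supported on $K'$.
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorems~\ref{th:main} and \ref{th:finite}]
The conditions are necessary, by Lemma~\ref{lem:weightnec} and \eqref{eq:nec}. Condition~\eqref{eq:weight} implies that $\beta\in Q\otimes\QQ$ and $\beta\geq0$. By Proposition~\ref{prop:deformed}, if a tuple satisfies the conditions of Theorem~\ref{th:main}, then a suitable multiple satisfies those of Theorem~\ref{th:finite}. So we assume the latter, and prove that $(\lambda_1,\dots,\lambda_s,\mu)\in\Gamma_s(\lg)$.

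Let $J$, $\gamma$ and $(\ul u,v)$ be given by Proposition~\ref{prop:descent}, so that \eqref{eq:extra} holds. Let $S$ be the support of $\gamma$, and set $M=J\cup S$. Since $\gamma$ is orthogonal to $J$, no vertex of $J-S$ is joined to $S$. So each connected component of $M$ is either a component of $S$ or disjoint from $S$.

Let $\bar u_j,\bar v\in W^M$ represent $u_j,v$ modulo $W_M$; then $\bar u_j\bleq\bar v$. Set
$$
\bar\lambda_j=\bar u_j\inv\lambda_j,\qquad\bar\mu=\bar v\inv\mu,\qquad\bar\beta=\sum_j\bar\lambda_j-\bar\mu .
$$
Proposition~\ref{prop:lift} for $\levi_J\subset\levi_M$, applied to \eqref{eq:extra}, gives
$$
(\bar\lambda_1,\dots,\bar\lambda_s,-\gamma,\bar\mu)\in\Gamma_{s+1}(\levi_M).
$$
In particular, $\bar\beta\geq\gamma$, and $\bar\beta$ is supported on $M$.

Let $K$ be a component of $M$, and set $\mu_K=\sum\bar\lambda_j-[\bar\beta]_K$. The element $\gamma-[\gamma]_K$ is a character of $\levi_K$. By the property of products,
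$$
(\bar\lambda_1,\dots,\bar\lambda_s,-[\gamma]_K,\mu_K)\in\Gamma_{s+1}(\levi_K).
$$
We claim that $(\bar\lambda_1,\dots,\bar\lambda_s,\mu_K)\in\Gamma_s(\levi_K)$. This is clear if $K\cap S=\emptyset$. Otherwise $[\gamma]_K$ has support $K$ and is $K$-antidominant, so $K$ has infinite type by Lemma~\ref{lem:Vinberg}(i). We have $[\bar\beta]_K\neq0$ and $[\bar\beta]_{\partial K}=0$. By Lemma~\ref{lem:two}, two of the $\bar\lambda_j$ are not $W_K$-invariant. The claim follows from Theorem~\ref{th:absorb} for $\levi_K$.

By the property of products again, $(\bar\lambda_1,\dots,\bar\lambda_s,\bar\mu)\in\Gamma_s(\levi_M)$. Proposition~\ref{prop:lift} for $\levi_M\subset\lg$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:BK}]
Assume (ii), and let $\mu$ be as in (i). We have to check \eqref{eq:weight}. Fix $j$ and set $\Lambda=\sum_{k\neq j}\lambda_k$. The inequalities with $u_j=v$ and $u_k=e$ for $k\neq j$ say that $w(\mu-\lambda_j)\leq\Lambda$ for all $w\in W$. The differences have bounded denominators, so we can choose $\omega\in W(\mu-\lambda_j)$ with $\theta=\Lambda-\omega$ of minimal height. Then $\omega$ is dominant. Suppose that $\Lambda$ is orthogonal to a component $K$ of the support of $\theta$. Then $[\theta]_K$ is $K$-antidominant, so $K$ has infinite type by Lemma~\ref{lem:Vinberg}(i). This contradicts (ii). Hence $\omega\in\Pi(\Lambda)$, by Lemma~\ref{lem:Kac}.

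Conversely, suppose that $\lambda_2,\dots,\lambda_s$ are orthogonal to a connected $K$ of infinite type. Let $\gamma\in\cK\cap Q$ have support $K$, and set $\mu=\sum\lambda_j-\gamma$. This weight is dominant. For $(\ul u,v)\in\cS$ we have $u_j\bleq v$, so $\beta(\ul u,v)\geq v\inv\gamma\geq\gamma\geq0$. But $\mu-\lambda_1$ is degenerate for $\lambda_2+\dots+\lambda_s$, so \eqref{eq:weight} fails.
\end{proof}

\section{Some technical lemmas}\label{sec:tech}

\subsection{Cartan matrices}

\begin{lemma}\label{lem:Vinberg}
Let $\theta\in Q_\RR$. Let $J\subset I$ have finite type, and let $K\subset I$ be connected of infinite type.
\begin{enumerate}
\item If $\theta$ is $J$-dominant and $[\theta]_i\geq0$ for all $i\notin J$, then $\theta\geq0$.
\item Some element of $\cK\cap Q$ has support $K$.
\item If $\theta\geq0$ is $K$-dominant, then $\theta$ is orthogonal to $K$ and $[\theta]_{\partial K}=0$. If moreover $K$ is indefinite, then $[\theta]_K=0$.
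\end{enumerate}
\end{lemma}

\begin{proof}
We use Vinberg's trichotomy \cite[Theorem~4.3]{Kac} for an indecomposable generalized Cartan matrix $C$ and real column vectors $x$:
\begin{itemize}
\item in finite type, $Cx\geq0$ implies $x\geq0$;
\item in affine type, $Cx\geq0$ implies $Cx=0$;
\item in indefinite type, $Cx\geq0$ and $x\geq0$ imply $x=0$.
\end{itemize}
In the last two cases, some $x$ with positive integral entries satisfies $Cx\leq0$. This gives (ii).

In (i), the element $\theta-[\theta]_J$ is $J$-antidominant. So $[\theta]_J$ is $J$-dominant, and hence nonnegative.

In (iii), $[\theta]_K$ is $K$-dominant for the same reason. It is therefore orthogonal to $K$, and zero in the indefinite case. Then $\theta-[\theta]_K$ is both $K$-dominant and $K$-antidominant, so it is orthogonal to $K$. This forces $[\theta]_{\partial K}=0$.
\end{proof}

\subsection{The Bruhat order on an orbit}\label{sec:bruhat}
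Let $\lambda\in P_{+,\QQ}$. The bijection $W^{I(\lambda)}\to W\lambda$ transports the Bruhat order to $W\lambda$. The resulting order is generated by the relations $\omega\bleq s_\alpha\omega$, where $\alpha$ is a positive real root with $\langle\omega,\alpha^\vee\rangle>0$. In particular, $\omega\bleq\omega'$ implies $\omega\geq\omega'$.

Passing to the shortest element of a left or right parabolic coset preserves the Bruhat order \cite[Proposition~2.5.1]{BB}. Hence $w\mapsto w\lambda$ is order preserving. For the same reason, if $\omega^J$ denotes the unique $J$-dominant element of $W_J\omega$, then
\begin{equation}\label{eq:proj}
\omega^J\bleq\omega,\qquad\text{and}\qquad\omega\bleq\omega'\ \Longrightarrow\ \omega^J\bleq(\omega')^J .
\end{equation}

\begin{lemma}\label{lem:affinebruhat}
If $A$ is affine and $\omega_0\in W\lambda$, then all but finitely many $\omega\in W\lambda$ satisfy $\omega\bgeq\omega_0$.
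\end{lemma}

\begin{proof}
Every proper subset of $I$ has finite type. So any $m+1$ consecutive letters of a reduced word involve all the simple reflections. By the subword property, $w\bgeq\sigma$ as soon as $l(w)\geq(m+1)\,l(\sigma)$.
\end{proof}

\begin{lemma}\label{lem:cofinal}
Assume that $A$ is indecomposable and not of finite type. Let $J\subsetneq I$ and $\lambda\in P_{+,\QQ}$.
\begin{enumerate}
\item If $\lambda$ is not $W$-invariant, then $W\lambda$ is infinite.
\item The orbit $W\lambda$ contains a cofinal sequence of $J$-dominant weights.
\item If $(\omega_n)$ is cofinal in $W\lambda$ and $\omega'_n\in W_J\omega_n$, then $(\omega'_n)$ is cofinal.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:Vinberg}(ii) for the transpose of $A$ gives $c=\sum c_i\alpha_i^\vee$, with all $c_i>0$ and all $\langle\alpha_k,c\rangle\leq0$. If $\chi$ is dominant and not $W$-invariant, then $\langle w\chi,c\rangle\geq\langle\chi,c\rangle>0$ for all $w$. So every element of $W\chi$ is positive on some simple coroot, and $W\chi$ has no minimal element for $\leq$. This proves (i).

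For (ii), we play the numbers game. Take $\chi\in P_+$ with $I(\chi)=J$. Run through $I$ cyclically, and apply $s_i$ to the current weight whenever that weight is positive on $\alpha_i^\vee$. By the above, this yields an infinite sequence $s_{i_1},s_{i_2},\dots$. Each word $s_{i_n}\cdots s_{i_1}$ is reduced and represents an element of $W^J$.

Suppose that a vertex $i$ is used only finitely often, while one of its neighbors is used infinitely often. Then the value of the current weight on $\alpha_i^\vee$ tends to $+\infty$, so $i$ must be used again, which is absurd. Since $I$ is connected, every vertex is used infinitely often. By the subword property, any given element of $W$ is below $w_n=s_{i_1}\cdots s_{i_n}$ for large $n$. The weights $w_n\lambda$ are $J$-dominant, because $w_n\inv\in W^J$. This proves (ii).

For (iii), let $\omega\in W\lambda$. By (ii), there is a $J$-dominant $\eta\bgeq\omega$. For large $n$ we have $\omega_n\bgeq\eta$, and then \eqref{eq:proj} gives $\omega'_n\bgeq\omega_n^J\bgeq\eta\bgeq\omega$.
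\end{proof}

\end{document}
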